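\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}

\title{Polynomials of random permutations\\ in representations of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take finitely many independent uniform permutations, or matchings, of $n$ points. We prove that, for any $\eta>0$, they are asymptotically strongly free simultaneously in all irreducible representations of the symmetric group of dimension between $2$ and $\exp(n^{1/2-\eta})$. The proof uses no moment computation. It is based on a Gibbs state and on fractional orientations of sparse graphs.

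It follows that the Schreier graph of the action on $k$-tuples is nearly Ramanujan for all $k\le n^{1/2-\eta}$. Earlier exponents did not exceed $1/12$.

The same estimate allows matrix coefficients of growing dimension. In the theorem of Bordenave and Collins on permutation matrices, this dimension can be raised from quasi-polynomial to $\exp(o(n))$. The conclusion fails in dimension $\exp(O(n\log n))$.
\end{abstract}

\section{Introduction}

\subsection{Polynomials in permutations}

Fix an integer $d\ge2$ and an involution $i\mapsto i^*$ of $[d]=\{1,\dots,d\}$. Let $\Gamma$ be the group with generators $g_1,\dots,g_d$ and relations $g_ig_{i^*}=e$. It is a free product of copies of $\mathbb Z$ and $\mathbb Z_2$. Its Cayley graph, with edges $\{g,g_ig\}$, is the $d$-regular tree. We write $|g|$ for the word length and $\lambda$ for the left regular representation. Our random model is the one of Bordenave and Collins \cite{BC19}.

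\begin{definition}[Symmetric random permutations]
The tuple $\sigma=(\sigma_1,\dots,\sigma_d)\in\cS_n^d$ satisfies $\sigma_{i^*}=\sigma_i^{-1}$ and is independent over the orbits $\{i,i^*\}$. If $i\ne i^*$, then $\sigma_i$ is a uniform permutation of $[n]$. If $i=i^*$, then $n$ is even and $\sigma_i$ is a uniform involution without fixed points. We denote by $\varphi:\Gamma\to\cS_n$ the homomorphism $g_i\mapsto\sigma_i$.
\end{definition}

A \emph{polynomial} of degree at most $q$ and size $r$ is an element $P=\sum_{|g|\le q}a_g\otimes g$ of $M_r(\dC)\otimes\dC[\Gamma]$. Its coefficients are deterministic. For a unitary representation $\rho$ of $\cS_n$, we compare the operators
$$
P_\rho=\sum_g a_g\otimes\rho(\varphi(g))\qquad\text{and}\qquad P_\star=\sum_g a_g\otimes\lambda(g).
$$
For a self-adjoint operator $X$, we set $s(X)=\max\spec(X)$.

Let $[n]_k$ be the set of $k$-tuples of distinct points of $[n]$. The \emph{level} of an irreducible representation of $\cS_n$ is the least $k$ such that it occurs in $\ell^2([n]_k)$. By the branching rule, this is the number of boxes below the first row of its Young diagram. Let $\cR_k$ be the set of irreducible representations of level between $1$ and $k$. These are the non-trivial constituents of $(\dC^n)^{\otimes k}$. The only element of $\cR_1$ is the standard representation, on the vectors of $\dC^n$ with zero sum.

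\subsection{Large $n$ limit, main result}

The main theorem of \cite{BC19} states that, for a fixed self-adjoint $P$ and for the standard representation, $\spec(P_\rho)$ converges in probability to $\spec(P_\star)$ in the Hausdorff distance $d_H$. We let both the level $k$ and the size $r$ grow with $n\ge2$. Set
\begin{equation}\label{eq:delta}
T=\frac{n}{k\log(rn^k)},\qquad \kappa=\min(k,\log n),\qquad \delta=\frac{\log(\kappa\log T)}{\log T}.
\end{equation}

\begin{theorem}\label{th:main}
There is a constant $C$, depending only on $d$ and $q$, with the following property. Assume that $T\ge16$, and let $P$ be a polynomial of degree at most $q$ and size $r$ with $\|P_\star\|\le1$. Then
$$
\dE\max_{\rho\in\cR_k}\big|\|P_\rho\|-\|P_\star\|\big|\le C\delta .
$$
If $P$ is self-adjoint, then moreover
$$
\dE\max_{\rho\in\cR_k}|s(P_\rho)-s(P_\star)|\le C\delta
\qquad\text{and}\qquad
\dE\max_{\rho\in\cR_k}d_H\big(\spec(P_\rho),\spec(P_\star)\big)\le C\delta^{1/3}.
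$$
\end{theorem}

The error $\delta$ tends to $0$ in each of the following regimes.
\begin{enumerate}[(a)]
\item $k\le n^{1/2-\eta}$ and $\log r\le n^{1-\eta}/k$, for a fixed $\eta>0$. Here $\delta=O(\log\log n/\log n)$.
\item $k$ is bounded and $r=\exp(o(n))$.
\item $r$ is bounded and $k\le\sqrt n/(\log n)^{\omega_n}$, where $\omega_n\to\infty$ arbitrarily slowly.
\end{enumerate}
Convergence of the norms for every fixed $P$ is called asymptotic strong freeness. In terms of dimensions, we obtain the following statement.

\begin{corollary}\label{cor:dim}
Fix $0<\eta<1/2$ and a polynomial $P$. Then $\max_\rho\big|\|P_\rho\|-\|P_\star\|\big|\to0$ in probability, where the maximum is over all irreducible representations of $\cS_n$ with $1<\dim\rho\le\exp(n^{1/2-\eta})$.
\end{corollary}

\subsection{Spectral gaps and tensor products}

The space $\ell^2([n]_k)$ is the sum of the constants and of representations in $\cR_k$. Hence Theorem \ref{th:main}, applied to $P=\sum_ig_i$, gives the next result.

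\begin{corollary}\label{cor:graph}
Fix $\eta>0$. With probability tending to one, simultaneously for all $k\le n^{1/2-\eta}$, the adjacency operator of the Schreier graph of $\sigma$ on $[n]_k$ has norm $2\sqrt{d-1}+o(1)$ on the orthogonal complement of the constants.
\end{corollary}

The case $k=1$ is Friedman's theorem \cite{Fri}. Strong convergence was proved for $k\le2$ in \cite{BC19}, and for every fixed $k$ by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH} with the polynomial method. The closest earlier work is that of Cassidy \cite{Cas}, who combined this method with new character estimates and with ideas of Magee and de la Salle \cite{MdlS}. His theorem covers $k\le n^{1/20-\eta}$, and the range $k\le n^{1/12-\eta}$ is reported for this approach in \cite{CGTvH}. For the unitary group, the analog of Corollary \ref{cor:dim} is proved in \cite{CGvH} up to dimension $\exp(n^{1/3-\eta})$. The case $k=n$, which is that of random Cayley graphs of $\cS_n$, is not settled here.

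\subsection{Coefficients of large dimension}

The question of how large $r$ may be goes back to Pisier \cite{Pis14}. For Gaussian and Haar unitary matrices, Chen, Garza-Vargas and van Handel \cite{CGvH} reach $r=\exp(o(n))$. Their argument uses exponential concentration of the norm, which fails for permutations. The largest range that we know of for permutation matrices is $r\le n^{(\log n)^{1-o(1)}}$, due to Bordenave and Collins \cite{BC23}. Regime (b) gives permutations the same range as the classical ensembles.

For one fixed polynomial in the standard representation, polynomial rates of convergence are known \cite{CGTvH,CGvH}, and we do not improve them. The next proposition shows that no such rate can hold uniformly in $r$. It also shows that (b) is optimal up to a logarithm in the exponent.

\begin{proposition}\label{prop:sharp}
Let $d\ge3$, $n\geq 2$, and let $\rho$ be the standard representation. There are self-adjoint polynomials $A$ and $A'$ of degree one such that, for every value of $\sigma$,
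\begin{enumerate}[(i)]
\item $A$ has size at most $n(n!)^d$, $\|A_\star\|=2\sqrt{d-1}$ and $s(A_\rho)=d$;
\item $A'$ has size at most $n^C$, $\|A'_\star\|\le1-1/(C\log n)^2$ and $s(A'_\rho)=1$, where $C=C(d)$.
\end{enumerate}
\end{proposition}

\subsection{Brief overview}

The lower bound on $s(P_\rho)$ is elementary and is proved in Section \ref{sec:lower}. By linearization, it is enough to prove the upper bound for a polynomial $A$ of degree one. There are two steps.
\begin{enumerate}
\item There is a unit vector $\Psi(\sigma)$ which nearly attains the top of the spectrum and is insensitive to the resampling of most edges of the Schreier graph on $[n]$. We take the square root of a Gibbs state. Its sensitivity, which we call its energy, is roughly $k\log(rn^k)$.
\item On a vector whose energy is much smaller than $n$, the quadratic form of $A$ is at most $s(A_\star)+o(1)$. This is Theorem \ref{th:energy}, our main technical result.
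\end{enumerate}
The ratio of these two energies is the parameter $T$. Small dense subgraphs, which are the main obstacle in moment methods, cause no difficulty: since $\Psi$ is normalized for each $\sigma$, they only contribute their probability to the error.

Section \ref{sec:reduction} deduces Theorem \ref{th:main} from Theorem \ref{th:energy}, which is proved in Section \ref{sec:energy}. Section \ref{sec:cor} contains the proof of Corollary \ref{cor:dim}, and Section \ref{sec:aux} the remaining proofs. Borrowed tools are credited where they appear.

\paragraph{Notation}
The letter $C$ denotes constants depending only on $d$ and $q$. Since $\|a_g\|\le\|P_\star\|$, we always have $\|P_\rho\|\le C\|P_\star\|$. In the proof of Theorem \ref{th:main} we may therefore assume that $\delta$ is smaller than any given constant. As $\delta\ge1/\log T\ge1/\log n$, both $T$ and $n$ are then large. Note also that $k\le\sqrt n$.

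\section{Lower bound on the edge of the spectrum}\label{sec:lower}

For $k=1$, a lower bound which is uniform in $r$ appears in \cite{BC23}.

\begin{proposition}\label{prop:lower}
Let $P$ be self-adjoint and as in Theorem \ref{th:main}. With probability at least $1-C/\sqrt n$, we have $s(P_\rho)\ge s(P_\star)-C/\log n$ for all $\rho\in\cR_k$.
\end{proposition}

\begin{proof}
Let $h=\lfloor\log n/(4\log d)\rfloor$. Reveal the points $\varphi(g)(1)$ and $\varphi(g)(2)$, $|g|\le h$, one at a time along the tree. There are at most $Cn^{1/4}$ steps, and each creates the first coincidence with probability at most $Cn^{-3/4}$. So with probability at least $1-C/\sqrt n$ these points are all distinct. We work on this event.

Let $\rho\in\cR_k$. It has a vector $u\ne0$ fixed by all permutations of some set of $n-k$ points. Since $\rho$ is non-trivial, $v=u-\rho(\tau)u\neq0$ for some transposition $\tau$. Then $\rho(\tau)v=-v$, and $v$ is fixed by the permutations of a set $Y$ of at least $n-k-2$ points not moved by $\tau$. After translating and normalizing $v$, we may assume that $\|v\|=1$, that $\tau=(1\,2)$, and that $Y$ contains all the other revealed points. For $0<|g|\le h$, the transposition $\varphi(g)\tau\varphi(g)^{-1}$ fixes $v$ and changes the sign of $\rho(\varphi(g))v$. These two vectors are thus orthogonal. Consequently, if $L=\lfloor(h-q)/4\rfloor$, the compression $P_\star^{L}$ of $P_\star$ to the ball of radius $2L$ is unitarily equivalent to a compression of $P_\rho$. Hence $s(P_\rho)\ge s(P_\star^L)$.

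Now pick $u$ uniformly modulo $L$, and cut the edges of the Cayley tree between the spheres of radii $p$ and $p+1$ for all $p\equiv u$. The pieces have diameter at most $2L$. Let $X_u$ be the direct sum of the compressions of $P_\star$ to the pieces. Invariance under right translations gives $s(X_u)\le s(P_\star^L)$. Two vertices at distance at most $q$ are separated with probability at most $q/L$, so $\|\dE X_u-P_\star\|\le C/L$. Therefore $s(P_\star)\le s(P_\star^L)+C/L$.
\end{proof}

\section{Vectors of low energy}\label{sec:reduction}

In this section and the next, $A=a_0\otimes e+\sum_{i=1}^da_i\otimes g_i$ is a polynomial of any size such that
\begin{equation}\label{eq:sym}
a_0^*=a_0,\qquad a_i^*=a_{i^*},\qquad\sum_{i=0}^d\|a_i\|\le1 .
\end{equation}

\subsection{An operator inequality}

Orient the Cayley tree towards a fixed end, and let $Q_i$ be the projection on the vertices whose outgoing edge has color $i$. Each vertex has one outgoing edge, and each edge is outgoing for one of its ends. The next lemma says that an approximate form of these two properties bounds the spectrum. It is a variant of the upper bound in Lehner's formula \cite{Leh}, and it uses the same tree recursion as \cite[Section 3]{BC19}. For scalar adjacency matrices, the use of orientations to bound eigenvalues appears in \cite{Hay}.

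\begin{lemma}\label{le:op}
Let $U_1,\dots,U_d$ be unitaries on a Hilbert space with $U_{i^*}=U_i^*$. Assume that operators $0\le Q_i\le1$ and $R_0,\dots,R_d\ge0$ satisfy
$$
\sum_{i=1}^dQ_i\le1+R_0\qquad\text{and}\qquad Q_i+U_i^*Q_{i^*}U_i\ge1-R_i\quad\text{for all } i\in[d].
$$
Then
$$
a_0\otimes1+\sum_{i=1}^da_i\otimes U_i\le s(A_\star)+2\sum_{i=0}^d1\otimes R_i .
$$
\end{lemma}

\begin{proof}
Let $\mu>s(A_\star)$. All compressions of $\mu-A_\star$ are positive and invertible. Remove the edge $\{e,g_i\}$ from the tree and compress $\mu-A_\star$ to the component of $g_i$. Let $\gamma_i>0$ be the $(g_i,g_i)$ block of the inverse of this compression, and set $B_i=a_i^*\gamma_ia_i$. Let $Z>0$ be the inverse of the $(e,e)$ block of $(\mu-A_\star)^{-1}$. The Schur complement formula and invariance under right translations give
$$
Z=\mu-a_0-\sum_jB_j,\qquad\gamma_i^{-1}=\mu-a_0-\sum_{j\ne i^*}B_j=Z+B_{i^*}.
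$$
Thus $B_i=a_i^*(Z+B_{i^*})^{-1}a_i$. This identity, for $i$ and for $i^*$, shows that
$$
\begin{pmatrix}B_i&-a_i^*\\-a_i&Z+B_{i^*}\end{pmatrix}\ge0
\qquad\text{and}\qquad
\begin{pmatrix}Z+B_i&-a_i^*\\-a_i&B_{i^*}\end{pmatrix}\ge0 .
$$
Tensor the first matrix with $1-Q_i$ and the second with $Q_i$. Add them, and evaluate the sum on vectors $(\xi,(1\otimes U_i^*)\xi)$. We get
$$
a_i\otimes U_i+a_{i^*}\otimes U_{i^*}\le(B_i+B_{i^*})\otimes1+Z\otimes\big(Q_i+U_i(1-Q_i)U_i^*\big).
$$
The hypothesis for $i^*$ reads $U_i(1-Q_i)U_i^*\le Q_{i^*}+R_{i^*}$. Summing over $i$ and dividing by two,
$$
a_0\otimes1+\sum_ia_i\otimes U_i\le\mu+Z\otimes\Big(R_0+\frac12\sum_{i=1}^dR_i\Big).
$$
Finally $0\le Z\le\mu-a_0\le\mu+1$, and we let $\mu$ decrease to $s(A_\star)\le1$.
\end{proof}

\subsection{Resampling in random cells}

We first fix the parameters. Let $K_d=12(d+1)2^d$ and
$$
\veps=c_0\delta,\qquad b=\lceil\kappa(\log T)^4\rceil,\qquad t=nT^{-3/4},
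$$
where $c_0=4(5+\log(2K_d))$. We may assume that $\veps\le1/4$. Since $\log b\le5\delta\log T$ and $\delta\log T\ge1$, we have
\begin{equation}\label{eq:par}
\kappa\veps^{-4}\le b,\qquad 2K_d\,b\le T^{\veps/4}\le T^{1/16},\qquad k/t\le T^{-1/4}\le C\veps^2 .
\end{equation}

A \emph{leg} is a pair $(x,i)\in[n]\times[d]$, with \emph{point} $x$ and \emph{color} $i$. Its \emph{partner} is the leg $(\sigma_i(x),i^*)$, and the two together form a \emph{link}. An orbit $\{i,i^*\}$ carries $n$ links if $i\ne i^*$, and $n/2$ links if $i=i^*$. In each link we call one leg left and the other right. If $i\neq i^*$ the left leg is the one of smaller color, and if $i=i^*$ it is chosen by a fair coin.

For each orbit, we distribute the links uniformly at random among labelled \emph{cells}, whose sizes are prescribed integers between $b$ and $2b$. All these choices are independent given $\sigma$. The two \emph{sides} of a cell $c$ are its set of left legs and its set of right legs. The links of $c$ define a bijection $\theta_c$ between its sides. We write $c(x,i)$ for the cell containing the leg $(x,i)$.

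The \emph{skeleton} $G$ is the list of the sides of all cells. The pair $(G,\theta)$ encodes bijectively $\sigma$ and the choices above, so it is uniformly distributed on its set of possible values. This has two consequences.
\begin{enumerate}[(F1)]
\item Given $G$, the bijections $\theta_c$ are independent and uniform.
\item For each $i\in[d]$, the sides of color $i$ form a uniform labelled partition of $[n]\times\{i\}$ with prescribed sizes. These $d$ partitions are independent.
\end{enumerate}
Let $E_c$ denote averaging over $\theta_c$, with $G$ and the other bijections fixed. The \emph{energy} of a function $\Psi$ of $\sigma$, with values in a Hilbert space, is
$$
\cE(\Psi)=\sum_c\dE\|\Psi-E_c\Psi\|^2 .
$$

Let $V_l\subset\ell^2([n]_l)$ be the subrepresentation formed by the functions whose sum over any one coordinate vanishes. An irreducible representation of level $l$ embeds in $V_l$. Indeed, it occurs in $\ell^2([n]_l)$ but not in $\ell^2([n]_{l-1})$, so the summation maps vanish on it.

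\begin{theorem}\label{th:energy}
There is a function $R(\sigma)\ge0$ with $\dE R\le C\veps$ such that the following holds. Let $A$ satisfy \eqref{eq:sym} and have any size $r'$. Let $1\le l\le k$, and let $\cK$ be a finite-dimensional Hilbert space. Then every function $\Psi$ of $\sigma$ with values in $\dC^{r'}\otimes V_l\otimes\cK$ satisfies
$$
\dE\langle\Psi,(A_{V_l}\otimes1)\Psi\rangle\le\dE\big[(s(A_\star)+R)\|\Psi\|^2\big]+\frac Ct\,\cE(\Psi).
$$
\end{theorem}

\subsection{The Gibbs state}

\begin{proposition}\label{prop:upper}
If $A$ has size $r$ and satisfies \eqref{eq:sym}, then $\dE\max_{\rho\in\cR_k}(s(A_\rho)-s(A_\star))_+\le C\delta$.
\end{proposition}

\begin{proof}
Replace $a_0$ by $a_0\oplus s(A_\star)$ and $a_i$ by $a_i\oplus0$. This preserves $s(A_\star)$ and replaces $s(A_\rho)$ by $\max(s(A_\rho),s(A_\star))$. After dividing by two, \eqref{eq:sym} holds again. So it suffices to prove that $\dE s(X)\le s(A_\star)+C\veps$, where $X=\bigoplus_{l=1}^kA_{V_l}$ and $A$ has size $r+1$. The dimension $D$ of $X$ satisfies $\log D\le2\log(rn^k)$. Set
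$$
\beta=\frac{\log(rn^k)}{\veps},\qquad\Omega=\frac{e^{\beta X}}{\tr e^{\beta X}},\qquad\Psi=\Omega^{1/2}.
$$
For every $\sigma$, the matrix $\Psi$ has Hilbert--Schmidt norm one. Moreover,
\begin{equation}\label{eq:gibbs}
s(X)\le\frac1\beta\log\tr e^{\beta X}=\tr(\Omega X)-\frac1\beta\tr(\Omega\log\Omega)\le\tr(\Omega X)+2\veps .
\end{equation}

We claim that $\cE(\Psi)\le\beta k/2$. For $u,v>0$, the Cauchy--Schwarz inequality gives the classical bound $(\sqrt u-\sqrt v)^2\le\frac14(u-v)(\log u-\log v)$. Apply it to the pairs of eigenvalues of two positive definite matrices $\Omega,\Omega'$, and sum with weights equal to the squared overlaps of the eigenvectors. This yields
$$
\tr(\Omega^{1/2}-\Omega'^{1/2})^2\le\tfrac14\tr\big[(\Omega-\Omega')(\log\Omega-\log\Omega')\big].
$$
Let the superscript $c$ indicate that $\theta_c$ has been resampled. Since $\tr\Omega=\tr\Omega^c$, the normalizing constants cancel in the last trace. Using that $(\sigma,\sigma^c)$ is exchangeable, we find
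$$
\cE(\Psi)=\frac12\sum_c\dE\|\Psi-\Psi^c\|^2\le\frac\beta8\sum_c\dE\tr\big[(\Omega-\Omega^c)(X-X^c)\big]=\frac\beta4\,\dE\tr\Big[\Omega\sum_c(X-E_cX)\Big].
$$
Fix $i$, and let $\pi$ be the representation on $\ell^2([n]_l)$. The permutation $\tau_c=\sigma_i^{-1}\sigma_i^c$ is supported on $\{y:c(y,i)=c\}$. Decompose $\ell^2([n]_l)$ according to the value of the tuple $(c(x_m,i))_{m\le l}$. Each $\pi(\tau_c)$ preserves every block, and is the identity on it unless $c$ appears in the tuple. Hence
$$
\Big\|\sum_c\big(\pi(\sigma_i)-\pi(\sigma_i^c)\big)\Big\|=\Big\|\sum_c(1-\pi(\tau_c))\Big\|\le2k .
$$
Averaging over the resamplings gives $\|\sum_c(X-E_cX)\|\le2k$, and the claim follows.

The matrix $\Psi$ is block diagonal. Its $l$-th block is a vector of $\dC^{r+1}\otimes V_l\otimes\cK$, where $\cK$ is the dual of $\dC^{r+1}\otimes V_l$. We apply Theorem \ref{th:energy} to each block and sum over $l$:
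$$
\dE\tr(\Omega X)\le s(A_\star)+\dE R+\frac{C\beta k}t\le s(A_\star)+C\veps+\frac{CT^{-1/4}}{\veps}.
$$
We conclude by \eqref{eq:par} and \eqref{eq:gibbs}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Let $P$ be self-adjoint. We lower its degree by Pisier's linearization \cite{Pis18}; see also \cite{BC23}. Let $B$ be the ball of radius $\lceil q/2\rceil$ in $\Gamma$, and let $\nu(w)$ be the number of pairs $(g,h)\in B^2$ with $g^{-1}h=w$. The block matrix $M=(a_{g^{-1}h}/\nu(g^{-1}h))_{g,h\in B}$ is Hermitian and $\|M\|\le C$. Let $u$ be the column $(1_r\otimes h)_{h\in B}$ and $W=(M+\|M\|)^{1/2}u$. Then $W^*W=P+|B|\,\|M\|$. The self-adjoint polynomial
$$
P'=\begin{pmatrix}0&W\\W^*&0\end{pmatrix}
$$
has degree at most $\lceil q/2\rceil$ and size at most $Cr$. In every unitary representation of $\Gamma$ we have $0\le s(P')\le C$ and $s(P)=s(P')^2-|B|\,\|M\|$. Therefore
$$
(s(P_\rho)-s(P_\star))_+\le C(s(P'_\rho)-s(P'_\star))_+ .
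$$
After a bounded number of steps the degree is one. Multiplying $r$ by a constant multiplies $\delta$ by at most a constant. So Propositions \ref{prop:upper} and \ref{prop:lower} give the bound on $|s(P_\rho)-s(P_\star)|$.

For a general $P$, the bound on the norms follows by considering $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$.

For the Hausdorff distance, take an interval of length $C$ containing all the spectra, and an $\eta$-net of it with at most $C/\eta$ points. For each $\mu$ in the net, apply the bound on $s$ to $-(P-\mu)^2$, noting that $s(-(X-\mu)^2)=-\mathrm{dist}(\mu,\spec X)^2$. Distances to a set are $1$-Lipschitz in $\mu$, and $|u-v|\le|u^2-v^2|^{1/2}$ for $u,v\ge0$. Hence the expected maximal Hausdorff distance is at most $2\eta+(C\delta/\eta)^{1/2}$. We take $\eta=\delta^{1/3}$. \qed

\section{Proof of Theorem \ref{th:energy}}\label{sec:energy}

\subsection{Overview of the proof}

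We write the proof for $l=k$. It applies without change to $l\le k$, with the same $\veps,b,t,\kappa$ and $R$. We normalize $\Psi$ by $\dE\|\Psi\|^2=1$.

Our aim is to construct the operators $Q_i$ of Lemma \ref{le:op}. Think of $x\in[n]_k$ as the positions of $k$ particles. Under $\sigma_i$, the particle $x_m$ crosses the cell $c(x_m,i)$. We decompose $\Psi$ according to the set $S$ of cells on which it depends. If the energy is small, then $S$ is typically small, so it spans a subgraph of the skeleton with barely more edges than vertices. Such a subgraph can be fractionally oriented with out-degrees close to one. The operator $Q_i$ measures the proportion of particles whose leg of color $i$ is outgoing.

There are two points to check. First, a cell is almost always in $S$ either before or after a particle crosses it. This is where the zero sums in $V_k$ are used. Second, the orientation seen by a typical particle is hardly affected by the moves of the other particles. This is the content of Lemma \ref{le:stab}.

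\subsection{Active cells}

Let $\cH$ be the space of functions $f(G,\theta,x)$, $x\in[n]_k$, with values in $\cK$ and squared norm $\dE\sum_x\|f\|^2$. We define unitaries on $\cH$ by
$$
(U_if)(G,\theta,x)=f(G,\theta,\sigma_i^{-1}x).
$$
We regard $\Psi$ as a unit vector of $\dC^{r'}\otimes\cH$. For an operator $X$ on $\cH$, we set $\langle X\rangle=\langle\Psi,(1\otimes X)\Psi\rangle$.

By (F1), the $E_c$ are commuting orthogonal projections on $\cH$. They also commute with multiplication by functions of $(G,x)$. We may thus identify a function $F(G,x,S)$, where $S$ is a set of cells, with the operator
$$
\sum_SF(G,x,S)\prod_{c\in S}(1-E_c)\prod_{c\notin S}E_c .
$$
This identification preserves products and inequalities. The cells of $S$ are called \emph{active}. The indicator of $c\notin S$ is $E_c$, and
$$
\langle|S|\rangle=\cE(\Psi).
$$
This is the Efron--Stein decomposition \cite{ES}. Treating $S$ as a record which is updated at each use of the randomness is the point of view of Zhandry's compressed oracles \cite{Zha}.

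We view $G$ as a bipartite multigraph. Its vertices are the points and the cells, and each leg $(y,i)$ is an edge between $y$ and $c(y,i)$. Points have degree $d$ and cells have degree at most $4b$.

\begin{definition}\label{def:contact}
Fix $(G,x,S)$ and a color $i$.
\begin{enumerate}[-]
\item We set $e_m=(x_m,i)$, $c_m=c(x_m,i)$, $\bc^i=(c_1,\dots,c_k)$ and $S^i=S\cup\{c_1,\dots,c_k\}$. A cell is \emph{shared} if it appears more than once in $\bc^i$.
\item The graph $H$ consists of the cells of $S$, all their legs, the points of these legs, and the points $x_1,\dots,x_k$. The graph $H^i\supset H$ is defined in the same way from $S^i$.
\item A \emph{contact} of $m$ is a leg $(y,i')\ne e_m$ of $c_m$ such that either $y\in\{x_1,\dots,x_k\}$, or another leg of $y$ belongs to a cell of $S^i$. Let $N_{i,m}$ be the number of contacts of $m$, and let
$$
J_i=\sum_{m=1}^k\IND(c_m\notin S)\,N_{i,m}.
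$$
\end{enumerate}
\end{definition}

\subsection{Fractional orientations}

A multigraph without loops is \emph{sparse} if it has at most $n$ vertices and every set of $v$ vertices spans at most $(1+\veps)v$ edges. An \emph{allocation} splits each edge $e$ between its ends $u,v$ into non-negative shares with $o(e,u)+o(e,v)=1$. The \emph{load} of $u$ is $\sum_eo(e,u)$. The next lemma uses a regularized form of Hajek's balanced allocations \cite{Haj}; see also \cite{AS}. It is proved in Section \ref{sec:aux}.

\begin{lemma}\label{le:bal}
One can assign to each sparse graph $K$ an allocation $o_K$, with all loads at most $1+4\veps$, such that for sparse graphs $K\subset K'$,
$$
\sum_{e\in K}\sum_{u\in e}\big(o_K(e,u)-o_{K'}(e,u)\big)^2\le4\veps^{-2}(\log n)\,\partial .
$$
Here $\partial$ is the number of pairs $(e,u)$ where $e$ is an edge of $K'$ not in $K$ and $u$ is an end of $e$ in $K$.
\end{lemma}

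We modify this allocation so that it is insensitive to the addition of leaves. Let $K$ be a sparse subgraph of $G$, let $z=(z_1,\dots,z_k)$ be a list of vertices of $K$, called \emph{marks}, and let $m\in[k]$. The \emph{core} of $K$ is its largest subgraph of minimal degree at least two. Parallel edges count as a cycle. We define an allocation $o_m(K,z)$ as follows.
\begin{enumerate}[-]
\item On the core, use the allocation which Lemma \ref{le:bal} assigns to the core.
\item In a component with a cycle, give each remaining edge to its end farther from the core.
\item In a tree component, choose a root and give each edge to its end farther from the root. The root is $z_l$, and we average over all $l\ne m$ such that $z_l$ lies in the component. If there is no such $l$, the root is the first vertex of the component in a fixed order.
\end{enumerate}
All loads are still at most $1+4\veps$.

Next, draw $p$ uniformly in $[1-\veps,1]$, and declare each edge of $G$ open independently with probability $p$. Let $\omega$ be the set of open edges, and let $K_\omega$ be the graph $K$ with its closed edges removed. For an edge $e$ of $K$, consider the quantity equal to $1$ if $e$ is closed, and to the share of $e$ given to its point by $o_m(K_\omega,z)$ if $e$ is open. Its expectation over $(p,\omega)$ is denoted by $w_m(e;K,z)\in[0,1]$. For every point $y$ and every cell $c$ of $K$, the bound on the loads gives
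\begin{equation}\label{eq:w}
\sum_{e\ni y}w_m(e;K,z)\le1+(4+d)\veps,\qquad\sum_{e\ni c}\big(1-w_m(e;K,z)\big)\le1+4\veps ,
\end{equation}
where the sums are over edges of $K$.

\begin{lemma}\label{le:stab}
In the setting of Definition \ref{def:contact}, if $H^i$ is sparse, then
$$
\sum_{m:\,c_m\in S}\big|w_m(e_m;H,x)-w_m(e_m;H^i,\bc^i)\big|\le3\veps k+C\kappa\veps^{-3}J_i .
$$
\end{lemma}

\begin{proof}
We build an intermediate graph $K$ from $H$. Attach each cell of $S^i\setminus S$ by one of the edges $e_l$ leading to it. Then attach each point of $H^i\setminus H$ by one of its edges in $H^i$. Thus $K$ is obtained from $H$ by attaching trees, each through an edge $e_l$, and it has the same vertices as $H^i$. Call the remaining edges of $H^i$ \emph{extra}, and let $j$ be their number. Suppose that a new cell was attached by $e_l$. Any other leg of this cell which is not a contact of $l$ leads to a new point of degree one in $H^i$, so it belongs to $K$. Hence $j\le J_i$.

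We use the same $\omega$ for $H$, $K$ and $H^i$. Only the indices $m$ with $e_m\in H_\omega$ contribute, and the edges $e_m$ are distinct. We bound the total change of their shares in two steps.

\medskip\noindent\emph{Step 1: from $o_m(H_\omega,x)$ to $o_m(K_\omega,\bc^i)$.}
The two graphs have the same core, so nothing changes in components with a cycle. Say that $l\in[k]$ is \emph{intact} if $e_l$ is an edge of $K_\omega$. Let $\mathcal T$ be a tree component of $K_\omega$ which contains $e_m$. Its intersection with $H$ is the component of $e_m$ in $H_\omega$. Let $N\ge1$ be the number of intact $l$ with $e_l\in\mathcal T$. Let $B$ be the number of non-intact $l$ such that $x_l$ or $c_l$ lies in $\mathcal T$. We claim that the share of $e_m$ changes by at most $B/N$.

Suppose that $N\ge2$. Both averages over the root involve the $N-1$ intact indices $l\ne m$, and at most $B$ further indices. For these intact indices, $x_l$ and $c_l$ are joined by $e_l\ne e_m$, so they lie on the same side of $e_m$. The change is therefore at most $B/(N-1+B)\le B/N$. If $N=1$ and $B\ge1$, the claim is trivial. If $N=1$ and $B=0$, then $\mathcal T$ contains no attaching edge. So $\mathcal T\subset H$, and both allocations are rooted at its first vertex. This proves the claim.

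The total change in $\mathcal T$ is thus at most $B$. A non-intact index is counted in at most two components, and the expected number of such indices is at most $\veps k+j$. This step contributes at most $2\veps k+2j$.

\medskip\noindent\emph{Step 2: from $o_m(K_\omega,\bc^i)$ to $o_m(H^i_\omega,\bc^i)$.}
The total change is zero if $j=0$, so it is at most $kj$. It remains to show that its expectation is also at most $\veps k+C\veps^{-3}j\log n$. Let $Z$ be the set of ends of extra edges, so that $|Z|\le2j$.

We first apply Lemma \ref{le:bal} to the cores of $K_\omega$ and $H^i_\omega$. A new core edge incident to the old core is either an extra edge, or the edge joining the old core to a pendant tree of $K_\omega$ which meets $Z$. These trees are disjoint from one another and from the old core. Hence $\partial\le2j$. Since $|a|\le\veps+a^2/\veps$, the edges $e_m$ in the core of $K_\omega$ contribute at most $\veps k+8\veps^{-3}j\log n$.

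For the other edges we use two monotone functions of $\omega$. Let $f_1(\omega)$ be the number of tree components of $K_\omega$ which meet $Z$. It is non-increasing and at most $2j$. Let $N_\omega(z)$ be the number of $l$ such that $c_l$ is connected to $z$ in $K_\omega$, and set
$$
f_2(\omega)=\sum_{z\in Z}\ \sum_{u=1}^{N_\omega(z)}\frac1u .
$$
It is non-decreasing and at most $2j(1+\log k)$. Let $e=e_m$ be an open edge outside the core of $K_\omega$. There are three cases.
\begin{enumerate}[-]
\item The component of $e$ has a cycle. If the pendant tree beyond $e$ avoids $Z$, the share of $e$ does not change. Otherwise, closing $e$ increases $f_1$ by one.
\item The component of $e$ is a tree, and $Z$ meets neither side of $e$, or both. In the first situation nothing changes. In the second, closing $e$ increases $f_1$ by one.
\item The component is a tree, and exactly one side $\mathcal T_e$ of $e$ avoids $Z$. Let $N$ and $N_e$ be the numbers of $l$ with $c_l$ in the component and in $\mathcal T_e$. If $N=1$, no other index $m$ belongs to this component, so all such components contribute at most $2j$. Let $N\ge2$. The share of the end of $e$ outside $\mathcal T_e$ is
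$$
\frac{|\{l\ne m:c_l\in\mathcal T_e\}|}{N-1}\le\frac{2N_e}N .
$$
In $H^i_\omega$, the tree $\mathcal T_e$ is still attached by $e$ only. So this share either becomes zero, or keeps its numerator while the denominator does not decrease. The change is at most $2N_e/N$. On the other hand, closing $e$ decreases $f_2$ by at least $N_e/N$.
\end{enumerate}
Let $f=2f_2-f_1$, a non-decreasing function with oscillation at most $Cj\log n$. We have shown that the edges outside the core contribute at most
$$
2j+\sum_{e\in\omega}\big(f(\omega)-f(\omega\setminus\{e\})\big).
$$
By the Margulis--Russo formula, the expectation of the last sum given $p$ is $p\frac{d}{dp}\dE_pf$. Its average over $p\in[1-\veps,1]$ is at most $C\veps^{-1}j\log n$. This completes Step 2.
\end{proof}

\subsection{Estimates on the random cells}

We say that $G$ is \emph{good} if every set of $v\le10bt$ vertices spans at most $(1+\veps)v$ edges. If $G$ is good and $|S^i|\le2t$, then $H^i$ has at most $10bt\le n$ vertices, so it is sparse.

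\begin{lemma}\label{le:good}
The probability that $G$ is not good is at most $T^{-1/4}$.
\end{lemma}

\begin{proof}
The graph $G$ has at most $(d+1)n$ vertices. Fix a set of $v\le10bt$ of them. Its points carry at most $dv$ legs, and its cells contain at most $4bv$ legs of each color. By (F2), any $u$ given legs all fall in these cells with probability at most $(4bv/n)^u$. By \eqref{eq:par}, $4bv/n\le T^{-1/2}$. We take $u=v+\lfloor\veps v\rfloor+1\ge v+(\veps v+1)/2$. A union bound shows that the probability in question is at most
$$
\sum_{v\ge1}\Big(\frac{3(d+1)n}v\Big)^v2^{dv}\Big(\frac{4bv}n\Big)^vT^{-(\veps v+1)/4}=T^{-1/4}\sum_{v\ge1}\big(K_d\,b\,T^{-\veps/4}\big)^v\le T^{-1/4}.\qedhere
$$
\end{proof}

Let $\Phi(\sigma)$ be the total number of fixed points of $\sigma_1,\dots,\sigma_d$. We have $\dE\Phi\le d$. The next two lemmas use that $\Psi$ depends on $\sigma$ only, and not on the choice of the cells.

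\begin{lemma}\label{le:contact}
For every $i$, we have
$$
\frac{\langle J_i\rangle}k\le\frac2b+\frac{Cb^2}n\big(k+\cE(\Psi)+\langle\Phi\rangle\big).
$$
\end{lemma}

\begin{proof}
Fix $m$, and write $c=c_m$ and $N=N_{i,m}$. We must bound $\langle E_cN\rangle$. All operators below preserve $(G,x)$, which determines $c$. The number $N$ depends on $S$ only through $S\setminus\{c\}$. It thus commutes with $E_c$ and with functions of $\theta_c$.

Let $D$ be the projection ``the partner of $e_m$ is a contact of $m$''. It is a function of $(G,x,\theta_c,S\setminus\{c\})$, and these variables commute. Then $N'=N-D$ counts the contacts outside the link of $e_m$. Let $\Lambda=\IND(N=1)$. We have
$$
N\IND(N\ge2)\le2N'\qquad\text{and}\qquad(1-D)\Lambda\le N'.
$$
Fix $(G,x,S\setminus\{c\})$ with $N=1$. Then $D$ is multiplication by the indicator that $\theta_c$ pairs $e_m$ with one specified leg. This event has probability at most $1/b$, so $\|E_cD\Lambda\|^2\le1/b$. It follows that
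$$
\langle E_c\Lambda\rangle=\|E_c\Lambda\Psi\|^2\le2\|E_cD\Lambda\Psi\|^2+2\|(1-D)\Lambda\Psi\|^2\le2/b+2\langle N'\rangle .
$$
Hence $\langle E_cN\rangle\le2/b+4\langle N'\rangle$.

It remains to bound $\langle N'\rangle$. Consider the legs of $c$ outside the link of $e_m$. Let $M_0$ be the number of them whose point is some $x_l$ or has a second leg in $c$. For a cell $c'\ne c$, let $M_{c'}$ be the number of them whose point is adjacent to $c'$, and set $M_{c'}=0$ if $c'=c$. By the definition of a contact,
\begin{equation}\label{eq:N'}
N'\le M_0+\sum_{c'}M_{c'}\big(\IND(c'\in\bc^i)+1-E_{c'}\big).
\end{equation}

Fix $\sigma$ and $x$. A given link other than that of $e_m$ lies in $c$ with probability at most $Cb/n$. Two such links both lie in $c$ with probability at most $Cb^2/n^2$. Suppose that a point $y$ has two legs in $c$. Then $y$ is a fixed point of $\sigma_i$, or an end of the link of $e_m$, or the common point of two other links of $c$. Therefore
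$$
\dE[M_0\mid\sigma]\le Cb(k+\Phi+b)/n .
$$
Now condition also on the content of a cell $c'$, that is, on its links and their left and right legs. If $e_m\notin c'$, each link other than that of $e_m$ still lies in $c$ with probability at most $Cb/n$. At most $4b$ points are adjacent to $c'$, so the conditional expectation of $M_{c'}$ is at most $Cb^2/n$. Both $\IND(c'\in\bc^i)$ and the vector $((1-E_{c'})\Psi)(x)$ are determined by the conditioning. Moreover $M_{c'}$ does not depend on $\theta_{c'}$, so it commutes with $E_{c'}$. Hence
$$
\langle M_{c'}(1-E_{c'})\rangle=\dE\sum_xM_{c'}\big\|((1-E_{c'})\Psi)(x)\big\|^2\le\frac{Cb^2}n\,\dE\|\Psi-E_{c'}\Psi\|^2 ,
$$
and similarly $\langle M_{c'}\IND(c'\in\bc^i)\rangle\le(Cb^2/n)\langle\IND(c'\in\bc^i)\rangle$. Summing over $c'$ in \eqref{eq:N'} gives $\langle N'\rangle\le Cb^2(k+\cE(\Psi)+\langle\Phi\rangle)/n$.
\end{proof}

We define an orthogonal projection $\Pi_{i,m}$ on $\cH$. It is zero on the configurations where $c_m$ is shared. On the other configurations, it averages over $x_m$ as $e_m$ runs through its side of $c_m$, with $G$, $\theta$ and the other particles fixed. No other particle has its leg of color $i$ in that side, so all these positions are allowed.

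\begin{lemma}\label{le:const}
We have $\langle\Pi_{i,m}\rangle\le1/b$.
\end{lemma}

\begin{proof}
Fix $\sigma$ and the $x_l$, $l\ne m$. Let $\psi(y)$ be the value of $\Psi$ at $x_m=y$, with $\psi(x_l)=0$. By the definition of $V_k$, we have $\sum_y\psi(y)=0$. Identify each side $L$ of color $i$ with its set of points. The corresponding contribution to $\|\Pi_{i,m}\Psi\|^2$ is at most $\sum_L|L|^{-1}\|\sum_{y\in L}\psi(y)\|^2$.

Given $\sigma$, a point belongs to $L$ with probability $|L|/n$. Two distinct points both belong to $L$ with a probability $p_L$ which does not depend on the points, except that it is zero if $i=i^*$ and they are matched by $\sigma_i$. Thus
$$
\dE\Big[\Big\|\sum_{y\in L}\psi(y)\Big\|^2\,\Big|\,\sigma\Big]=\frac{|L|}n\|\psi\|^2-p_L\big(\|\psi\|^2+\IND(i=i^*)\langle\psi,\psi\circ\sigma_i\rangle\big)\le\frac{|L|}n\|\psi\|^2 .
$$
There are at most $n/b$ sides of color $i$, and the lemma follows.
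\end{proof}

\subsection{The operators $Q_i$}

We define a function $Q_{i,m}$ of $(G,x,S)$. If $G$ is not good or $|S^i|>2t$, we set $Q_{i,m}=1$. Otherwise,
$$
Q_{i,m}=w_m(e_m;H^i,\bc^i)\,\IND(c_m\in S\text{ or }c_m\text{ is shared}).
$$
Let $Q_i=\frac1k\sum_mQ_{i,m}$, so that $0\le Q_i\le1$. We check the two hypotheses of Lemma \ref{le:op}.

\begin{lemma}\label{le:vertex}
We have $\sum_iQ_i\le1+R_0$, where
$$
R_0=C\veps+d\,\IND(G\text{ is not good})+\frac{d|S|}t+\frac{C\kappa}{\veps^3}\sum_i\frac{J_i}k .
$$
\end{lemma}

\begin{proof}
This is an inequality between functions of $(G,x,S)$. We may assume that $G$ is good and $|S|\le t$. Then $|S^i|\le2t$ for all $i$. If $c_m\notin S$ is shared, then $m$ has a contact, so there are at most $J_i$ such indices. By Lemma \ref{le:stab},
$$
kQ_i\le\sum_{m:\,c(x_m,i)\in S}w_m((x_m,i);H,x)+3\veps k+C\kappa\veps^{-3}J_i .
$$
The pair $(H,x)$ does not depend on $i$. We sum over $i$ and use the first inequality of \eqref{eq:w} at each point $x_m$.
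\end{proof}

\begin{lemma}\label{le:edge}
For all $i$ and $m$, we have $Q_{i,m}+U_i^*Q_{i^*,m}U_i\ge1-6\veps-\Pi_{i,m}$.
\end{lemma}

\begin{proof}
Fix $G$, a tuple of cells $\bc$, and a set $S'$ of cells containing those of $\bc$. Let $\cH_i$ be the subspace of $\cH$ on which the skeleton is $G$, $\bc^i=\bc$ and $S^i=S'$. We have $c(\sigma_i(y),i^*)=c(y,i)$, and on $\cH_i$ the move $U_i$ involves only the bijections $\theta_c$ with $c\in\bc$. Hence $U_i$ maps $\cH_i$ onto $\cH_{i^*}$. All operators in the statement thus preserve $\cH_i$, and it suffices to argue on this subspace. We may assume that $G$ is good and $|S'|\le2t$, since otherwise $Q_{i,m}=1$.

The graph $H^i$ on $\cH_i$ and the graph $H^{i^*}$ on $\cH_{i^*}$ are the same graph $H'$, spanned by the legs of the cells of $S'$. Let $c=c_m$, let $h=e_m$, and let $h'$ be the partner of $h$. Set
$$
\alpha=1-w_m(h;H',\bc),\qquad\alpha'=1-w_m(h';H',\bc).
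$$
Since $h$ and $h'$ are distinct legs of $c$, \eqref{eq:w} gives $\alpha+\alpha'\le1+4\veps$. If $c$ is shared, the left-hand side in the statement is multiplication by $2-\alpha-\alpha'$, and we are done.

Assume that $c$ is not shared. Then $\theta_c$ does not affect the moves of the other particles. Regard $(\theta_c,h)$ as a pair of independent uniform variables, with $h$ ranging over the legs of color $i$ in $c$, and keep all other variables fixed. Then $E=E_c$ is the conditional expectation given $h$, and $E'=U_i^*E_cU_i$ is the conditional expectation given $h'$. We have
$$
Q_{i,m}+U_i^*Q_{i^*,m}U_i=(1-\alpha)(1-E)+(1-\alpha')(1-E').
$$
Given the side containing $h$, the legs $h$ and $h'$ are independent and uniform on opposite sides. So $EE'=E'E$ is the conditional expectation given that side, and $EE'=E\,\Pi_{i,m}\le\Pi_{i,m}$. In particular $F=(1-E)(1-E')$ is a projection, and $2-E-E'=1+F-EE'$.

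A side has at least $b$ legs, so \eqref{eq:w} gives $\|\alpha E'\|^2=\|E'\alpha^2E'\|\le2/b$. Also, $\alpha$ commutes with $E$, and $1-E=F+E'(1-E)$. Hence
$$
\alpha(1-E)-F\alpha F=(1-E)\alpha E'(1-E)+(1-E)E'\alpha F
$$
has norm at most $2\sqrt{2/b}$. The same holds for $\alpha'(1-E')-F\alpha'F$. We obtain
$$
Q_{i,m}+U_i^*Q_{i^*,m}U_i\ge1+F-EE'-F(\alpha+\alpha')F-\frac6{\sqrt b}\ge1-\Pi_{i,m}-4\veps-\frac6{\sqrt b}.
$$
Finally $6/\sqrt b\le6\veps^2\le2\veps$ by \eqref{eq:par}.
\end{proof}

\subsection{End of the proof}

We apply Lemma \ref{le:op} on $\cH$, with $R_0$ as in Lemma \ref{le:vertex} and $R_i=6\veps+\frac1k\sum_m\Pi_{i,m}$. Lemma \ref{le:const} gives $\langle R_i\rangle\le7\veps$ for $i\in[d]$. By \eqref{eq:par}, we have $\kappa\veps^{-3}\le\veps b$, $b^3/n\le1/t$ and $k/t\le C\veps$. So Lemma \ref{le:contact} gives
$$
\langle R_0\rangle\le C\veps+d\,\langle\IND(G\text{ is not good})\rangle+\frac Ct\big(\cE(\Psi)+\langle\Phi\rangle\big).
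$$
Since $\Psi$ depends only on $\sigma$, this proves the inequality of Theorem \ref{th:energy} with
$$
R(\sigma)=C\Big(\veps+\dP(G\text{ is not good}\mid\sigma)+\frac{\Phi(\sigma)}t\Big).
$$
By Lemma \ref{le:good} and \eqref{eq:par}, $\dE R\le C\veps$. \qed

\section{Proof of Corollary \ref{cor:dim}}\label{sec:cor}

Tensoring with the sign representation transposes the Young diagram. Up to this operation, we may assume that the first row of the diagram of $\rho$ has at least $\sqrt n$ boxes.

Suppose that the level is at least $p$, where $p\le\sqrt n$. Then the diagram contains a subdiagram with $p$ boxes in the first row and $p$ boxes below it. Fix a standard ordering of these lower boxes, and interleave it with the first row according to a ballot sequence. Each ballot sequence gives a different standard tableau. So $\dim\rho$ is at least the $p$-th Catalan number, which is at least $2^{p-1}$. Therefore, for large $n$, each $\rho$ in the corollary is such that $\rho$ or $\rho\otimes\mathrm{sgn}$ lies in $\cR_k$, with $k=\lceil2n^{1/2-\eta}\rceil$.

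The character $\chi=\mathrm{sgn}\circ\varphi$ of $\Gamma$ has at most $2^d$ possible values. We have $P_{\rho\otimes\mathrm{sgn}}=P^\chi_\rho$, where $P^\chi=\sum_g\chi(g)a_g\otimes g$, and $P^\chi_\star$ is unitarily equivalent to $P_\star$. It remains to apply Theorem \ref{th:main} to $P$ and to these finitely many polynomials. \qed

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Proof of Lemma \ref{le:bal}}

Let $\eta=\veps^2/(2\log n)$, and write $L(u)$ for the load of $u$. We define $o=o_K$ as the unique allocation minimizing
$$
\sum_uL(u)^2+\eta\sum_e\sum_{u\in e}o(e,u)^2 .
$$
If $e$ has ends $u,v$ and $o(e,u)>0$, then moving a small share from $u$ to $v$ cannot lower this sum. Hence $L(v)\ge L(u)-\eta$. Let $W_a=\{u:L(u)\ge a\}$. Every edge which gives load to $W_a$ has both ends in $W_{a-\eta}$. Since $K$ is sparse,
$$
a|W_a|\le(1+\veps)|W_{a-\eta}| .
$$
So $|W_{a-\eta}|\ge(1+\veps)|W_a|$ whenever $a\ge(1+\veps)^2$. Suppose that some load exceeds $1+4\veps\ge(1+\veps)^2+\veps$. We can then iterate $\lfloor\veps/\eta\rfloor+1$ times, and $K$ has more than $(1+\veps)^{\veps/\eta}\ge n$ vertices. This contradiction proves the bound on the loads.

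Let $o'=o_{K'}$, with loads $L'$. For $u\in K$, let $\zeta(u)\ge0$ be the part of $L'(u)$ which comes from edges outside $K$. Then $\sum_u\zeta(u)\le\partial$. We compare $o$ with the restriction of $o'$ to $K$, and $o'$ with the allocation equal to $o$ on $K$ and to $o'$ elsewhere. The first order optimality conditions give
$$
\sum(L(u)+\eta\,o(e,u))(o'-o)(e,u)\ge0,\qquad\sum(L'(u)+\eta\,o'(e,u))(o-o')(e,u)\ge0 ,
$$
where the sums are over $e\in K$ and $u\in e$. Adding them, we find
$$
\eta\sum(o-o')^2(e,u)\le\sum_{u\in K}(L-L')(u)\,(L'-\zeta-L)(u)\le\sum_{u\in K}\zeta(u)L'(u)\le2\partial .
$$
This is the required bound. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

(i) This follows the idea of Pisier's example \cite{Pis14}. Let $a_0=0$ and $a_i=\bigoplus_\tau\rho(\tau_i)$, where $\tau$ runs over all possible values of $\sigma$. The $a_i$ define a unitary representation of $\Gamma$, so $\|A_\star\|=2\sqrt{d-1}$ by Fell's absorption principle. Since $\rho$ is real, $\rho\otimes\rho$ has an invariant vector. The block $\tau=\sigma$ of $A_\rho$ therefore has the eigenvalue $d$.

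(ii) The Schreier graph of $\sigma$ on $[n]$ has degree $d\ge3$, so it has a cycle of length $O(\log n)$. Contract this cycle to a vertex. The ball of radius $\log_2n+2$ around that vertex cannot be a tree. Hence the Schreier graph contains a connected subgraph with at most $C\log n$ vertices, with no leaf, and with one more edge than vertices. Such a graph is a subdivision of one of three fixed multigraphs. Taking the colors of the legs into account, there are at most $n^C$ possible isomorphism types $K$ as $\sigma$ varies.

For each type $K$, let $a_i^K$ be the matrix indexed by the vertices of $K$ whose $(v,u)$ entry is $(\deg u\deg v)^{-1/2}$ if the leg $(u,i)$ is present and leads to $v$, and zero otherwise. Let $A'$ have coefficients $a_0=0$ and $a_i=\bigoplus_Ka_i^K$.

The operator $A'_\star$ is a direct sum of normalized adjacency operators of the universal covers of the graphs $K$. Each cover is a tree of minimal degree at least three, with every edge subdivided at most $C\log n$ times. Its isoperimetric constant is at least $1/(C\log n)$, and Cheeger's inequality gives the bound on $\|A'_\star\|$.

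In the permutation representation on $\dC^n$, the block $K$ is the normalized adjacency operator of an $n$-lift of $K$. If $\iota$ embeds $K$ in the Schreier graph, the vertices $(u,\iota(u))$ form a component of this lift. The eigenvalue $1$ then has multiplicity at least two, while it is simple on $K$. Hence $s(A'_\rho)=1$. \qed

\end{document}
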